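\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{jthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Meromorphic differentials and positive flags]{Meromorphic differentials and positive configurations of flags on a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Stokes data of the Hitchin section in every rank $n$, on a compact Riemann surface with poles of higher order whose leading terms have distinct eigenvalues. These data are totally positive, and each totally positive datum comes from exactly one tuple of meromorphic differentials with given principal parts. This parametrizes the Fock--Goncharov higher Teichm\"uller spaces of marked bordered surfaces, and the spaces of convex polygons in $\R P^{n-1}$. It extends to all ranks a theorem of Gupta, which is the nonlinear counterpart of the Gupta--Wolf theorem on measured foliations with poles. The proof uses a deformation that raises the orders of the poles, and an a priori estimate for harmonic maps of infinite energy.
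\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $g$, with canonical bundle $K$. When $g\geq 2$, the space $H^0(\Sigma,K^2)$ has two descriptions that do not involve the complex structure. Hubbard and Masur \cite{HM} identified it with the space of measured foliations. Hitchin \cite{Hi1} and Wolf \cite{Wo} identified it with Teichm\"uller space, and Wolf showed that the first description is the large-scale limit of the second. The second one extends to all ranks, and higher Teichm\"uller theory is built on that extension (\cite{Hi2,FG}; see also \cite{La}).

\begin{jthm}[Hitchin, Fock--Goncharov]
For $g\geq 2$, Hitchin's equation identifies $\bigoplus_{k=2}^nH^0(\Sigma,K^k)$ with the space of positive representations of $\pi_1\Sigma$ in $\PGL_n(\R)$.
\end{jthm}

Gupta and Wolf \cite{GW} extended the Hubbard--Masur theorem to poles of higher order. They found that the foliation determines the differential once principal parts are prescribed at the poles. Gupta \cite{Gu} then proved the same statement with crowned hyperbolic surfaces in place of foliations. In higher rank, the natural replacements for crowned surfaces are the positive configurations of flags of Fock and Goncharov. These are defined combinatorially. Their relation to meromorphic differentials has, to our knowledge, been established only in low rank or in the presence of rotational symmetry. Here we establish it in every rank.

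Let $\mathcal P\subset\Sigma$ consist of $b\geq1$ points and put $X=\Sigma\setminus\mathcal P$. Consider a tuple $q=(q_2,\dots,q_n)$, where $q_k$ is a meromorphic $k$-differential that is holomorphic on $X$. Its \emph{eigenforms} are the roots $\lambda_1,\dots,\lambda_n$ of
\[
\chi_q(\lambda)=\lambda^n+q_2\lambda^{n-2}+\dots+q_n .
\]
A pole is \emph{regular of slope $s>0$} if $\lambda_j=(a_j+o(1))\,d(z^{-s})$ there, with distinct constants $a_j$. For $n=2$ this just means that $q_2$ has a pole of order $2s+2\geq3$.

Hitchin's equation attaches to $q$ a flat real vector bundle on $X$. The growth rates of its flat sections define a flag for almost every direction of approach to a pole. We call the monodromy together with these flags the \emph{Stokes configuration} of $q$. It is \emph{positive} if the flags, in their cyclic order, are limits of totally positive tuples. Precise definitions are in \S2. Our main result is the following.

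\begin{thm}\label{main}
Let $n\geq2$. At each $p\in\mathcal P$ prescribe a regular principal part $P_p$ of slope $s_p$, where $s_p>1$ if $X=\C$. Then
\begin{itemize}
\item[(i)] every tuple $q$ with these principal parts has a positive Stokes configuration, and
\item[(ii)] every positive Stokes configuration arises from exactly one such $q$.
\end{itemize}
The resulting bijection is a homeomorphism, and both spaces are homeomorphic to $\R^D$, where
\[
D=(n^2-1)(2g-2+b)+n(n-1)\sum_{p\in\mathcal P}s_p .
\]
\end{thm}

Two special cases concern familiar spaces.

\begin{cor}\label{corFG}
Suppose that each $2s_p$ is an integer. Then the tuples with the given principal parts parametrize the Fock--Goncharov space of positive framed $\PGL_n(\R)$-local systems on the bordered surface of genus $g$ that has $2s_p$ marked points on the boundary circle corresponding to $p$.
\end{cor}

A \emph{convex $N$-gon} in $\R P^{n-1}$ is a sequence of $N$ points with lifts to $\R^n$ whose ordered $n\times n$ minors are all positive.

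\begin{cor}\label{corpoly}
Polynomial differentials on $\C$ with $\deg q_n=d\geq1$, and $\deg q_k<kd/n$ for $k<n$, determine a convex $(n+d)$-gon in $\R P^{n-1}$. Those with a given principal part parametrize all such polygons up to projective equivalence. In particular, if $n$ and $d$ are coprime, these polygons are parametrized by the polynomials
\[
\lambda^n-z^d+\sum_{n(i+1)+d(j+1)<nd}c_{ij}\,z^i\lambda^j,\qquad c_{ij}\in\C,\quad i,j\geq0 .
\]
\end{cor}

\textit{Remarks.} (i) For $n=2$, the number $D$ is the dimension of the space of foliations in \cite{GW}. Our principal parts omit the imaginary parts of the residues, which are then determined by the configuration. This takes the place of the compatibility condition in \cite{GW}.

(ii) On $\C$, the condition $s_p>1$ excludes only constant differentials. We do not treat poles whose leading term has repeated eigenvalues, or groups other than $\PGL_n(\R)$.\\

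The case $n=2$ of Theorem \ref{main} is due to Gupta \cite{Gu}, following work of Han, Tam, Treibergs and Wan \cite{HTTW} on the plane. Dumas and Wolf \cite{DW} showed that polynomial cubic differentials correspond to convex polygons in $\R P^2$, and Nie \cite{Ni} treated meromorphic cubic differentials. Tamburelli and Wolf \cite{TW} studied polynomial quartic differentials and raised the question of general $n$. Evans \cite{Ev} studied the group $G_2$. These four papers concern minimal surfaces: they set $q_2=0$ and let the principal part vary. Their parametrizations therefore use a different slice from ours, and we do not reprove them.

Stokes data of rotationally symmetric solutions were computed in \cite{GIL,Mo1}. The general wild non-abelian Hodge correspondence is due to Biquard and Boalch \cite{BB}, but it does not identify the image of the Hitchin section. The expectation that this image is described by positive Fock--Goncharov coordinates is part of the picture of Gaiotto, Moore and Neitzke \cite{GMN}.\\

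The proof has three steps. For integer slopes, we show that positivity is an open and closed condition on $q$, and check it on a symmetric power of a harmonic map to $\mathbb H^2$. This is modelled on the argument for closed surfaces in \cite{FG}. For most fractional slopes there is no such point to start from. So, secondly, we approximate $q$ by tuples with poles of larger, integer slope, while keeping control of the flat sections along finitely many rays all the way to the poles. Thirdly, we show that $q$ stays bounded when its Stokes configuration does. As in \cite{GW}, the difficulty here is that the harmonic maps have infinite energy. We compare them with model maps in all exterior powers at once. This bounds their derivatives without any bound on their distance from the models. Invariance of domain then finishes the proof.

\section{Background}

Throughout, $G=\PGL_n(\R)$, and we assume $s_p>1$ if $X=\C$.

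\subsection{Principal parts}

Let $z$ be a coordinate centered at $p$, and let $s=d/m>0$ be a fraction in lowest terms. We use $w=z^{-s}$ as a coordinate on the universal cover of the punctured disk.

\begin{defn}
A germ $q$ has a \emph{regular pole of slope $s$} if $\lambda_j=(a_j+o(1))\,dw$ with distinct $a_j\in\C$. Two such germs have the same \emph{principal part} if their eigenforms can be numbered so that
\[
\lambda_j-\lambda_j'=(i\beta_j+o(1))\,dz/z,\qquad \beta_j\in\R .
\]
For $P=(P_p)$, we write $\cQ(P)$ for the set of global tuples with these principal parts.
\end{defn}

By the implicit function theorem, $\lambda_j/dw$ is a convergent power series in $z^{1/m}$. A loop around $p$ permutes the eigenforms and multiplies $w$ by a primitive $m$-th root of unity. So the set $\{a_j\}$ is invariant under the $m$-th roots of unity, and $m$ divides $n$ or $n-1$. Put
\[
\psi_j=2\,\Re\int\lambda_j ,
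\]
with constants chosen so that $\sum\psi_j=0$. On a sector of finite angle, the principal part determines $\psi_j$ up to a bounded function.

\begin{lem}\label{affine}
$\cQ(P)$ is a real affine space of dimension $D$.
\end{lem}

\begin{proof}
Near a pole, identify a $k$-differential with its coefficient of $(dz/z)^k$. The $k$-differentials that are $o(|z|^{-(k-1)s_p})$ at each $p$ are the sections of a line bundle $L_k$, and
\begin{equation}\label{RR}
\deg L_k=k(2g-2+b)+\sum_p\big(\lceil (k-1)s_p\rceil-1\big)>2g-2 .
\end{equation}
Hence $H^1(L_k)=0$, and the polar terms of order at least $(k-1)s_p$ can be prescribed freely. In particular $\cQ(P)$ contains some $q^0$.

The eigenforms of $q$ and $q^0$ differ by $O(1)$ exactly when $q_k-q^0_k=O(|z|^{-(k-1)s})$ for all $k$. In that case
\[
\lambda_j-\lambda_j^0=-(\chi_q-\chi_{q^0})(\lambda^0_j)/\chi_{q^0}'(\lambda_j^0)+o(1).
\]
The limit of this vector at $p$ is an injective linear function of the coefficients of $z^{-(k-1)s}$ in $q_k-q_k^0$. There are $\nu_p=\lfloor (n-1)/m\rfloor$ such coefficients. The limit has sum zero and is constant on the cycles of the monodromy permutation. Such vectors also form a space of dimension $\nu_p$. So the purely imaginary limits form a real space of dimension $\nu_p$.

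Thus $\cQ(P)$ is affine. By Riemann--Roch its dimension is
\[
2\sum_k h^0(L_k)+\sum_p\nu_p=(n^2-1)(2g-2+b)+\sum_p\sum_{j=1}^{n-1}\big(\lfloor js_p\rfloor+\lceil js_p\rceil\big).
\]
Pair $j$ with $n-j$ if $m$ divides $n$, and with $n-1-j$ otherwise. This shows that the inner sum is $n(n-1)s_p$.
\end{proof}

\subsection{Positive tuples of flags}

Let $F_0$ be the standard flag in $\R^n$ and $F_\infty$ the opposite one. We write $F^k$ for the $k$-dimensional member of a flag $F$. Let $U$ be the group of lower unitriangular matrices, and $x_i(t)=I+tE_{i+1,i}$. Let $T\subset G$ be the diagonal torus, $T_{>0}$ its identity component, and $\delta=\diag(1,-1,1,\dots)$. We need two results of Lusztig \cite{Lu}.

\begin{itemize}
\item[(P1)] If $(i_1,\dots,i_l)$ is a reduced word for $\sigma\in S_n$, then $x_{i_1}(t_1)\cdots x_{i_l}(t_l)$ maps $\R^l_{>0}$ homeomorphically onto a set $U(\sigma)$ that depends only on $\sigma$. For the longest permutation this is an open subset $U_{>0}$ of $U$. Its closure $U_{\geq0}$ consists of the totally non-negative matrices in $U$. An element $u\in U_{\geq 0}$ lies in $U(\sigma)$ exactly when $(F_0,uF_0)$ has relative position $\sigma$.
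\item[(P2)] $U_{>0}F_0=U_{>0}^{\top}F_\infty$. We denote the closure of this set by $\cF_{\geq0}$.
\end{itemize}

A tuple of flags is \emph{positive} if it is $G$-equivalent to
\begin{equation}\label{normal}
(F_\infty,\ F_0,\ u_1F_0,\ u_1u_2F_0,\ \dots,\ u_1\cdots u_rF_0)
\end{equation}
with all $u_i\in U_{>0}$. This is an open condition. Fock and Goncharov \cite{FG} proved the following.

\begin{itemize}
\item[(P3)] Positivity is preserved by cyclic permutation, by reversal and by passing to subtuples. A tuple placed at the vertices of a triangulated polygon is positive if the triple of each triangle and the quadruple of each pair of adjacent triangles are positive.
\end{itemize}

We call a tuple \emph{non-negative} if it is a limit of positive tuples. A \emph{minimal gallery} from $F_0$ to $F_\infty$ is the sequence of coordinate flags $\sigma F_0$, where $\sigma$ runs through the prefixes of a reduced word for the longest permutation. Translating by $G$ defines minimal galleries for any transverse pair.

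\begin{lem}\label{flags}
\begin{itemize}
\item[(a)] A non-negative tuple whose first flag is transverse to all the others is equivalent to \eqref{normal} with $u_i\in U_{\geq0}$.
\item[(b)] A transverse pair in a non-negative tuple can be moved to $(F_\infty,F_0)$ so that the flags on one side of the pair lie in $\cF_{\geq0}$ and those on the other side lie in $\delta\cF_{\geq0}$.
\item[(c)] Let $(A,B',B,A')$ be non-negative. If $A'$ is transverse to $A$ and $B'$ is transverse to $B$, then $A$ is transverse to $B$.
\item[(d)] Inserting minimal galleries between some consecutive flags of a positive tuple gives a non-negative tuple.
\end{itemize}
\end{lem}

\begin{proof}
Statements (a) and (b) hold for positive tuples, since $U_{>0}^{-1}=\delta U_{>0}\delta$. Given a convergent sequence of positive tuples, move the chosen transverse pair to $(F_\infty,F_0)$ by a convergent sequence in $G$. It remains to apply elements of $T$. Since $T_{>0}$ preserves $U_{>0}$, we may take these to be sign matrices, which are constant along a subsequence. Now pass to the limit.

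For (c), fix $k$ and put $[E,F]=|E^k\wedge F^{n-k}|$, using chosen representatives of the subspaces. We claim that
\[
[A,B]\,[B',A']\geq[B',B]\,[A,A'].
\]
The inequality does not depend on the representatives and is preserved under limits. So we may assume that $(B,B',A,A')=(F_\infty,F_0,uF_0,uvF_0)$ with $u,v\in U_{>0}$. It then says that the lower left minor of size $n-k$ of $uv$ is at least that of $v$, which follows from the Cauchy--Binet formula. Hence $[A,B]\neq0$ for every $k$.

For (d), use (P3) to write the tuple as a translate of \eqref{normal} that begins with $F_\infty$ and ends with $F_0$, so that the insertion takes place at the end. Let $(i_1,i_2,\dots)$ be the word of the gallery, with prefixes $\sigma_k$. The flag $x_{i_1}(1)\cdots x_{i_k}(1)F_0$ equals $v\sigma_kF_0$ for some upper unitriangular $v$. Applying $\diag(1,t,\dots,t^{n-1})$ gives
\[
x_{i_1}(t)\cdots x_{i_k}(t)F_0\longrightarrow\sigma_kF_0\qquad(t\to\infty).
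\]
Replace each $x_i(t)$ by a nearby element of $U_{>0}$. This yields positive tuples arbitrarily close to the required one, and the process can be repeated at the next place.
\end{proof}

\subsection{Stokes configurations}\label{sec:stokes}

Add to $X$ a circle of directions at each pole, and pass to the universal cover. Its boundary is a cyclically ordered union of lines, or a single circle if $X=\C$. We use $\theta=\arg w$ as a coordinate on the boundary, so one circuit of a pole has length $2\pi s$. A boundary point $\theta$ is \emph{generic} if the numbers $\Re(a_je^{i\theta})$ are distinct.

\begin{defn}\label{defstokes}
A \emph{Stokes configuration} consists of a homomorphism $\rho:\pi_1X\to G$ and a $\rho$-equivariant map $\xi$ from generic boundary points to flags, subject to one condition. For each generic $\theta$ there is a splitting of $\R^n$ into lines $\ell_1,\dots,\ell_n$ such that, for all generic $\theta'\in[\theta,\theta+\pi]$, the space $\xi^k(\theta')$ is the sum of the $\ell_j$ with the $k$ largest values of $\Re(a_je^{i\theta'})$.

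The configuration is \emph{positive} if $\xi$ takes every finite cyclically ordered set to a non-negative tuple. We write $\cX^+$ for the space of positive configurations modulo $G$.
\end{defn}

A configuration is determined by $\rho$ and finitely many flags, and this gives the topology. The flags $\xi(\theta)$ and $\xi(\theta+\pi)$ are transverse, and they determine the lines $\ell_j$.

At a non-generic $\theta$, the order of the numbers $\Re(a_je^{i\theta})$ changes by the permutation $\sigma(\theta)$ that reverses each block of equal values. In an interval of length $\pi$ each pair is exchanged once. So the product of these permutations over such an interval is the longest one, and their lengths add. Relative positions multiply when lengths add, and the intermediate flags are then unique. The condition in Definition \ref{defstokes} is therefore equivalent to the following one:
\begin{equation}\label{jumps}
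\text{$\xi$ is locally constant, and its jump at $\theta$ has relative position $\sigma(\theta)$.}
\end{equation}
The flags on $[\theta,\theta+\pi]$ then lie in order on a minimal gallery.

The function $\sigma(\theta)$ has period $2\pi/m$. It follows that the permutations in one period have total length $n(n-1)/m$, and that together they involve every simple transposition.

If each $2s_p$ is an integer, a \emph{chain} is the set of all lifts of the points $\theta_p+\pi\Z$, for some generic $\theta_p$.

\begin{lem}\label{chain}
\begin{itemize}
\item[(a)] In a positive configuration, the flags at two points are transverse if the points lie on different boundary lines. The same holds if they lie on one boundary component at distance at least $\pi$ (in both directions, if $X=\C$).
\item[(b)] Suppose that each $2s_p$ is an integer, and fix a chain. A Stokes configuration is positive if and only if all cyclically ordered tuples of its flags on the chain are positive. This is an open condition on $\rho$ and these flags.
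\end{itemize}
\end{lem}

\begin{proof}
For (a), apply Lemma \ref{flags}(c), taking for $A'$ and $B'$ the flags at distance $\pi$ before $A$ and $B$.

If the configuration is positive, its flags on the chain are pairwise transverse by (a). Their tuples are then positive by Lemma \ref{flags}(a) and (P1). The converse is Lemma \ref{flags}(d). Finally, triangulate the bordered surface with vertices on the chain. By (P3), only finitely many triples and quadruples need to be checked, so the condition is open.
\end{proof}

\subsection{Harmonic metrics}

Choose a square root of $K$, and let $E=\bigoplus_{i=0}^{n-1}K^{(n-1)/2-i}$ on $X$. Locally we identify $E$ with $\mathcal O[\lambda]/(\chi_q)$, using the basis $1,\lambda,\dots,\lambda^{n-1}$. Let $\Phi$ be multiplication by $\lambda$. The Higgs bundles $(E,\Phi)$ form the \emph{Hitchin section}. The formula
\[
\langle a,a'\rangle=\sum_j a(\lambda_j)\,a'(\lambda_j)/\chi_q'(\lambda_j)
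\]
defines a holomorphic non-degenerate symmetric pairing, for which $\Phi$ is symmetric.

A Hermitian metric $h$ is \emph{harmonic} if $\nabla=\nabla_h+\Phi+\Phi^{*}$ is flat. It is \emph{compatible} if $h(a,a')=\langle a,\overline{a'}\rangle$ for an antilinear involution of $E$. When both hold, the fixed points of the involution form a flat real bundle. In a flat frame, $h$ is an equivariant harmonic map to the positive symmetric matrices of determinant one, and
\begin{equation}\label{MC}
\Phi=-\tfrac12(h^{-1}dh)^{1,0}.
\end{equation}

Li and Mochizuki \cite{LM} proved that a compatible harmonic metric exists whenever the eigenforms are distinct at some point. They also proved that it is unique when the poles are regular. We call it $h_q$, and write $\rho_q:\pi_1X\to G$ for its monodromy.

The next estimate is known (see \cite{Mo2,LM}). We include a proof in the appendix because we need uniform constants.

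\begin{lem}\label{decay}
Suppose that on a disk $|w|<R$, with $R\geq1$, we have $\lambda_j=\mu_j\,dw$, where $|\mu_j|\leq A$ and $|\mu_i-\mu_j|\geq1/A$ for $i\neq j$. Let $H$ be the matrix of a compatible harmonic metric in an eigenframe that is orthonormal for $\langle\ ,\ \rangle$. Then $|H-I|+|dH|\leq Ce^{-cR}$ at the center, where $C,c>0$ depend only on $n$ and $A$.
\end{lem}

Applying $H^{-1/2}$ to the eigenframe gives a real $h$-orthonormal frame $f_1,\dots,f_n$. In this frame
\begin{equation}\label{conn}
\nabla=d+\diag(d\psi_j)+\cR,\qquad |\cR|\leq Ce^{-cR}|dw| .
\end{equation}
Near a regular pole we can take $R=|w|/2$.

We also use Levinson's theorem \cite{Le} in the following form. Suppose that each $\psi_i-\psi_j$ is monotone along a line or half-line, and that $\eta=\int|\cR|$ is small there. Then there are flat sections equal to $e^{-\psi_j}(f_j+O(\eta))$ along the whole path, with constants depending only on $n$. (Integrate each component from the end that makes its exponential kernel at most one, and iterate.)

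On the ray $w=te^{i\theta}$ with $\theta$ generic, the rates $\lim t^{-1}\log|e|_h$ of non-zero flat sections $e$ thus take the $n$ distinct values $-2\Re(a_je^{i\theta})$. Let $\xi_q(\theta)$ be the resulting filtration by growth.

\begin{lem}\label{half}
Let $\theta$ be generic, and let $\Pi=\{\Im(e^{-i\theta}w)>R\}$ with $R$ large. There is a flat basis $e_1,\dots,e_n$ such that, on $\Pi$, the metric $h_q$ is at bounded distance from the metric in which the $e_j$ are orthogonal with $|e_j|=e^{-\psi_j}$. The pair $(\rho_q,\xi_q)$ is a Stokes configuration, with $\ell_j=\R e_j$.
\end{lem}

\begin{proof}
Levinson's theorem applies on each line parallel to $\partial\Pi$. Parallel transport over a bounded $w$-distance has bounded norm, so the growth flags at the two ends of each line are $\xi_q(\theta)$ and $\xi_q(\theta+\pi)$. These flags determine the lines spanned by Levinson's sections. So those lines do not depend on the path.

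Let $e_j$ span the $j$-th of them, and put $\alpha_j=e^{\psi_j}h(e_j,f_j)$. Throughout $\Pi$, the direction of $e_j$ is close to that of $\pm f_j$. So \eqref{conn} gives $|d\alpha_j|\leq C|\cR|\,|\alpha_j|$, and $\log|\alpha_j|$ is bounded on $\Pi$. This proves the first claim. The second follows because a ray with direction in $(\theta,\theta+\pi)$ eventually lies in $\Pi$.
\end{proof}

\begin{lem}\label{cont}
Let $q^i\to q$ locally uniformly on $X$, where all the tuples have regular poles, possibly of different slopes. Then $h_{q^i}\to h_q$ smoothly on compact sets.

Suppose also that a radial segment ending at a pole has a direction that is generic for all the tuples. Assume that along it the real parts of the eigenforms of each tuple are distinct, and that the errors $\cR$ have a common integrable bound. Then the flags in this direction converge.
\end{lem}

\begin{proof}
Lemma \ref{decay} bounds the metrics locally away from the zeros of the discriminant of $q$. For a fixed smooth metric $h_0$ we have locally $\Delta\log\tr(h_0^{-1}h_{q^i})\geq-C$ \cite[Lemma 3.1]{Si1}. So the bound extends over these isolated zeros. By elliptic regularity the metrics subconverge to a compatible harmonic metric, which must be $h_q$.

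At a point far along the segment, Levinson's theorem places each flag uniformly close to a coordinate flag of the frame $(f_j)$. The frames at that point converge, and so does parallel transport to the base point. Letting the point tend to the pole proves the second claim.
\end{proof}

In particular, when the slopes are fixed, $\rho_q$ and the flags in generic directions depend continuously on $q$.

Finally we record a Bochner formula. Let $h$ be a harmonic metric and $\phi$ any metric on a flat real bundle. In a flat frame put $a=h^{-1}$, and write $\nabla$ for the gradient of matrix entries. Then $\Delta a=\nabla a\,a^{-1}\nabla a$. The \emph{tension} of $\phi$ is $\tau=\phi^{-1/2}(\Delta\phi-\nabla\phi\,\phi^{-1}\nabla\phi)\phi^{-1/2}$. Put
\[
\Theta=\tr(a\phi),\qquad Z=\phi^{1/2}\,\nabla a\,a^{-1/2}+\phi^{-1/2}\,\nabla\phi\,a^{1/2}.
\]
Expanding gives $\Delta\Theta=|Z|^2+\tr(\phi^{1/2}a\phi^{1/2}\tau)$ and $\nabla\Theta=\tr(Za^{1/2}\phi^{1/2})$. The second identity implies $|\nabla\Theta|^2\leq|Z|^2\Theta$. Hence
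\begin{equation}\label{bochner}
\Delta\Theta\geq|Z|^2-|\tau|\,\Theta,\qquad \Delta\log\Theta\geq-|\tau| .
\end{equation}

\section{Space of positive Stokes configurations}

In this section we put coordinates on $\cX^+$. We follow the construction in \cite{FG}, except that a triangle at the boundary carries a word dictated by the pole.

\begin{prop}\label{coords}
There are a continuous injection $\kappa:\cX^+\to\R^D$ and a continuous family of Stokes configurations $\mathsf C(x)$, $x\in\R^D$, such that $\mathsf C(\kappa(c))$ represents $c$ for every $c\in\cX^+$.
\end{prop}

The surjectivity of $\kappa$ will come out of the proof of Theorem \ref{main}.

\subsection{Fans}

Fix permutations $\sigma_1,\dots,\sigma_r$ of total length $l$ that together involve every simple transposition. A \emph{fan} of this type is a tuple equivalent to \eqref{normal} with $u_i\in U(\sigma_i)$. We call its first flag the \emph{apex}. By Lemma \ref{flags}(a) and (P1), a non-negative tuple is such a fan if its first flag is transverse to the others, and the others have successive relative positions $\sigma_i$.

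The $i$-th subdiagonal entry of $u_1\cdots u_r$ is the sum of the parameters of all the factors $x_i$, so it is positive. Hence a unique element of $G$ puts the fan in the form \eqref{normal} with all these entries equal to $1$. The fans of a given type, modulo $G$, therefore form a product of open simplices, homeomorphic to $\R^{l-(n-1)}$.

\subsection{The plane}

Suppose that $X=\C$, and fix a generic $\theta$. By Lemma \ref{chain}(a), the flags of a positive configuration on $[\theta+\pi,\theta+2\pi s-\pi]$ form a fan with apex $\xi(\theta)$. This interval consists of $m(s-1)$ periods. So $l=n(n-1)(s-1)$, and $l-(n-1)=D$.

The remaining flags are determined by the transverse pairs $\xi(\theta),\xi(\theta\pm\pi)$. Any fan of this type can be completed in this way, and the result satisfies \eqref{jumps}. This proves Proposition \ref{coords} for the plane.

\subsection{The general case}

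Suppose that $X\neq\C$. Mark one generic point on each boundary circle, and triangulate the bordered surface with these vertices. There are $6g-6+4b$ interior edges. There are $b$ triangles with one side on the boundary, and $4g-4+2b$ triangles with none. A lift of an interior edge joins different boundary lines.

Consider a positive configuration. By Lemma \ref{chain}(a), each interior triangle carries a positive triple, which is a fan with $l=n(n-1)/2$. Each boundary triangle carries a fan with $l=n(n-1)s_p$. It consists of the flags along the boundary side, with the opposite vertex as apex.

Now orient an interior edge, with flags $(E,E')$. By a \emph{frame} we mean an element of $G$ that takes this pair to $(F_\infty,F_0)$. In an adjacent triangle, the flag at the third vertex is transverse to $E$ or to $E'$. We choose one of these once and for all, taking the apex if it is a boundary triangle. In a frame the third flag is then $uF_0$ or $u^{\top}F_\infty$, with $u\in U$. The subdiagonal entries of $u$ are non-zero, by \S3.1 and (P3). So the triangle singles out the frame in which they all equal $1$.

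The frames given by the two adjacent triangles differ by an element of $T$. In the frame of Lemma \ref{flags}(b), the subdiagonal entries are positive on one side and negative on the other, by (P2). So this element lies in $\delta T_{>0}\cong\R^{n-1}$.

Let $\kappa$ record the fans and these elements. The number of coordinates is
\[
(4g-4+2b)\tfrac{n(n-1)}2+n(n-1)\sum_p s_p+(n-1)\big[(6g-6+4b)-(4g-4+3b)\big],
\]
which equals $D$.

Conversely, take any values of the coordinates. Place one fan in normal form, and develop across the edges of the lifted triangulation. Each step is forced and depends continuously on the coordinates. Fans have trivial stabilizer, so the result is equivariant for a unique $\rho$. It satisfies \eqref{jumps}. This defines $\mathsf C(x)$ and proves Proposition \ref{coords}. \qed

\section{Proof of Theorem \ref{main}}

\section*{Uniqueness}

\begin{prop}\label{unique}
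If $q,q'\in\cQ(P)$ have equivalent Stokes configurations, then $q=q'$.
\end{prop}

\begin{proof}
Identify the two configurations, and write $h,h'$ for the harmonic maps. On each half-plane of Lemma \ref{half} they have the same lines $\ell_j$, and the functions $\psi_j-\psi_j'$ are bounded. Finitely many half-planes cover a punctured neighborhood of each pole. So $\Theta=\tr(h^{-1}h')$ is bounded on $X$.

By \eqref{bochner}, $\Theta$ is subharmonic. It is therefore constant, and $Z=0$. The last equation says that $h^{-1}dh=h'^{-1}dh'$. By \eqref{MC} the two Higgs fields have the same characteristic polynomial.
\end{proof}

\section*{Existence}

We first prove part (i) of the theorem, and then the estimate that gives surjectivity.

\subsection{Integer slopes}

\begin{prop}\label{integer}
If $q$ has regular poles of integer slopes, then $(\rho_q,\xi_q)$ is positive.
\end{prop}

\begin{proof}
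Fix the slopes. The tuples with regular poles of these slopes form the complement of a proper algebraic subset of a complex vector space, so they form a connected set. Any finite set of directions that are generic for $q$ remains generic for nearby tuples, and the flags vary continuously. Positivity is therefore a closed condition. It is open by Lemma \ref{chain}(b). It remains to find one positive example.

First let $n=2$. Choose a quadratic differential with poles of orders $2s_p+2$; it necessarily has zeros. Compatible metrics are diagonal, and Hitchin's equation is the Gauss equation of a spacelike surface of constant mean curvature in Minkowski space. By \cite{Wa,WA}, this equation has a unique solution on $\widetilde X$ with complete induced metric. The associated harmonic map $\widetilde X\to\mathbb H^2$, which is the Gauss map, is a diffeomorphism onto its image. By uniqueness the solution descends to $X$, so it is $h_q$.

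Along a generic ray, this map converges to the point $\xi_q(\theta)$ of $\partial\mathbb H^2=\R P^1$. Finitely many such rays can be completed to an embedded star in $\widetilde X$, whose image is again embedded. So their limit points are in weak cyclic order, and they form a non-negative tuple.

For general $n$, take the $(n-1)$-st symmetric power of this harmonic bundle. Its eigenforms are $(n+1-2j)\lambda$, where $\pm\lambda$ are the original ones. So its poles are regular with the same slopes. If $v$ is a local generator of the summand $K^{(n-1)/2}$, then the vectors $\Phi^iv$, $0\le i<n$, form a basis. Moreover $\langle\Phi^iv,v\rangle$ vanishes for $i<n-1$ and is a non-zero constant for $i=n-1$. After rescaling $v$, this identifies the bundle and its pairing with a point of the Hitchin section.

The flags of this point are the images of the previous ones under the Veronese map. That map takes cyclically ordered tuples in $\R P^1$ to positive tuples of flags. So this point is positive.
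\end{proof}

\subsection{Raising the order of the poles}

\begin{prop}\label{positive}
If $q$ has regular poles, then $(\rho_q,\xi_q)$ is positive.
\end{prop}

\begin{proof}
Fix a finite cyclically ordered set of generic boundary points. At a pole of slope $s=d/m$, choose a large integer $N$ such that $m$ divides $d+N$. Move the given points slightly, without changing their flags or their order, so that $z^N>0$ on each of the corresponding rays.

Near the pole,
\[
q_k=\big(c_k+O(|z|^{1/m})\big)\,dw^k,
\]
where $c_k=0$ unless $m$ divides $k$. For $\varepsilon>0$ put $\gamma=1+(\varepsilon/z)^N$. Then $c_k(\gamma^{k/m}-1)\,dw^k$ is a Laurent polynomial in $z$ whose coefficients tend to zero with $\varepsilon$. By \eqref{RR} there are global tuples $q^\varepsilon\to q$ such that, at every pole and uniformly in $\varepsilon$,
\[
q_k^\varepsilon=\big(c_k\gamma^{k/m}+O(|z|^{1/m})\big)\,dw^k .
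\]
Where $|\gamma|\geq1$, their eigenforms satisfy
\begin{equation}\label{raised}
\lambda_j^\varepsilon=\big(a_j+O(|z|^{1/m})\big)\,\gamma^{1/m}\,dw ,
\end{equation}
again uniformly. So $q^\varepsilon$ has a regular pole of integer slope $(d+N)/m$. Its configuration is positive by Proposition \ref{integer}.

We check the hypotheses of Lemma \ref{cont} on the chosen rays. There $\gamma$ is real and at least $1$. By \eqref{raised}, the rays are generic for $q^\varepsilon$, and the real parts of the eigenforms are distinct on a terminal segment that does not depend on $\varepsilon$.

Next, let $z$ be a point of such a segment, and put $r=|z|^{-s}\gamma(z)^{1/m}\geq|z|^{-s}$. Consider the disk about $z$ of radius $c_0|z|$, where $c_0$ is small and depends only on $N$. On it, $|\gamma|\geq1$ and $|\gamma|$ is comparable to $\gamma(z)$. After rescaling the coordinate by $r/|z|$, Lemma \ref{decay} applies with $R=c_0r$ and with $A$ independent of $z$ and $\varepsilon$. Thus
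\[
|\cR|\leq Cre^{-cr}\,\frac{|dz|}{|z|}\leq C'\exp(-c'|z|^{-s})\,\frac{|dz|}{|z|},
\]
which is integrable and independent of $\varepsilon$.

Hence the flags of $q^\varepsilon$ on these rays converge to those of $q$. A limit of non-negative tuples is non-negative.
\end{proof}

\subsection{Model metrics}

Fix a smooth conformal metric on the compact surface $\Sigma$, and a closed disk $\mathbb D\subset X$. From now on, norms, integrals and Laplacians refer to this metric.

\begin{lem}\label{model}
For $x$ in a compact subset of $\R^D$, the flat bundle of $\mathsf C(x)$ carries a metric $\phi_x$ of determinant one with the following properties.
\begin{itemize}
\item[(a)] Its tension on $X$ and its derivative on $\mathbb D$ are bounded uniformly in $x$.
\item[(b)] If $\mathsf C(x)$ is the configuration of some $q\in\cQ(P)$, then $\phi_x$ is at bounded distance from $h_q$.
\end{itemize}
\end{lem}

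We do not claim that the bound in (b) is uniform.

\begin{proof}
It suffices to work locally in $x$. Fix $q^0\in\cQ(P)$ and a pole. On the universal cover of its circle of directions, choose an increasing sequence of generic angles $\theta_\alpha$, with gaps less than $\pi$, that is invariant under translation by $2\pi s$. Choose vectors $e_j^\alpha$, continuous in $x$, that span the lines of Definition \ref{defstokes} for $[\theta_\alpha,\theta_\alpha+\pi]$.

When two of these intervals overlap, the two bases define the same flags on the overlap. So $e_j^\beta=\sum_iM_{ij}e_i^\alpha$, where $M_{ij}=0$ unless $i=j$ or $\Re((a_i-a_j)e^{i\theta})>0$ throughout the interior of the overlap. Rescale the bases successively so that all $M_{jj}=1$ and each basis has determinant $\pm1$.

The loop $\zeta$ around the pole then takes $e_j^\alpha$ to $t_je^{\zeta\alpha}_{\zeta j}$. The numbers $t_j$ do not depend on $\alpha$, and $\prod|t_j|=1$. Put
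\[
\hat\psi_j=\psi_j^0+\beta_j\theta+c_j ,
\]
and require that $\hat\psi_{\zeta j}\circ\zeta-\hat\psi_j=\log|t_j|$. This linear system has a unique solution in which $\beta_j$ is constant, and $c_j$ has mean zero, on each cycle of $\zeta$. The solution is continuous in $x$, and $\sum\hat\psi_j=0$.

Let $\phi^\alpha$ be the metric in which the $e_j^\alpha$ are orthogonal with lengths $e^{-\hat\psi_j}$. It is harmonic, because the functions $\hat\psi_j$ are harmonic. The loop $\zeta$ permutes these metrics. The orthonormal frames of $\phi^\alpha$ and $\phi^\beta$ differ by the matrix $(M_{ij}e^{\hat\psi_j-\hat\psi_i})$. On any closed subsector of the open overlap this matrix is $I+O(e^{-c|w|})$, with the same bound on its derivatives.

Patch the $\phi^\alpha$ by an equivariant partition of unity in $\theta$, and normalize the determinant. The tension of the result decays exponentially in $|w|$, so it is bounded in the metric of $\Sigma$. Extend over the compact part of $X$ by another partition of unity. This gives (a). Part (b) follows from Lemma \ref{half}, since $\psi_j-\hat\psi_j$ is bounded on each sector.
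\end{proof}

\subsection{A uniform bound}

\begin{prop}\label{proper}
If $x=\kappa(\rho_q,\xi_q)$ stays in a compact subset of $\R^D$, then $q$ stays in a bounded subset of $\cQ(P)$.
\end{prop}

\begin{proof}
Put $h=h_q$ and $\phi=\phi_x$. Below, $C$ denotes constants that do not depend on $q$. For $1\leq k<n$, let $\Theta_k$ and $Z_k$ be the quantities in \eqref{bochner} for the metrics induced by $h$ and $\phi$ on the $k$-th exterior power. By Lemma \ref{model}, $M_k=\sup\Theta_k$ is finite, and
\[
\Delta\Theta_k\geq|Z_k|^2-C\Theta_k,\qquad \Delta\log\Theta_k\geq-C .
\]
We have no bound on $M_k$, and we will not need one.

The function $\log(\Theta_k/M_k)$ is bounded, so the second inequality persists across the punctures. Its supremum is zero, so Green's formula on $\Sigma$ bounds its mean from below. Next, integrate the first inequality against logarithmic cutoff functions at the punctures, whose Laplacians tend to zero in $L^1$. Together these give
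\[
\int_X|\log(\Theta_k/M_k)|\leq C,\qquad \int_X|Z_k|^2\leq CM_k .
\]
By Chebyshev's inequality there is a set $W_q\subset\mathbb D$, of at least half the area of $\mathbb D$, on which $|Z_k|^2\leq C\Theta_k$ for all $k$.

At a point of $W_q$, choose a flat frame in which $\phi=I$ and $a=h^{-1}=\diag(\alpha_1,\dots,\alpha_n)$, with $\alpha_1\geq\dots\geq\alpha_n$. Let $A=a^{-1/2}\nabla a\,a^{-1/2}$ and $B=\nabla\phi$. Denote by $A^{(k)}$ and $B^{(k)}$ the induced derivations of the $k$-th exterior power, and put $\alpha_J=\prod_{j\in J}\alpha_j$. Then
\[
(Z_k)_{IJ}=\alpha_I^{1/2}A^{(k)}_{IJ}+B^{(k)}_{IJ}\alpha_J^{1/2}.
\]
Take $I=\{1,\dots,k\}$. Then $\alpha_I\geq\alpha_J$ for every $J$, and $\Theta_k\leq\binom nk\alpha_I$. It follows that $|A^{(k)}_{IJ}|\leq C$ for every $J$.

Up to sign, these entries include $A_{11}+\dots+A_{kk}$ and all $A_{ij}$ with $i\leq k<j$. Since $A$ is symmetric and trace-free, letting $k$ vary gives $|A|\leq C$. By \eqref{MC}, $|\Phi|_h\leq C$ on $W_q$, and so each $q_k$ is uniformly bounded on $W_q$.

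Each $q_k$ lies in a fixed finite-dimensional vector space. Suppose that its norm tended to infinity along a sequence. The normalized differentials would subconverge uniformly on $\mathbb D$ to a non-zero holomorphic differential. This limit would vanish on a set of positive area, which is impossible.
\end{proof}

\subsection{Finishing the proof}

Part (i) of Theorem \ref{main} is Proposition \ref{positive}. So we have a map $\mathsf S:\cQ(P)\to\cX^+$. The composition $\kappa\circ\mathsf S$ is continuous by Lemma \ref{cont}, injective by Proposition \ref{unique}, and proper by Proposition \ref{proper}.

By Lemma \ref{affine}, it is a map between real affine spaces of the same dimension $D$. Its image is open by invariance of domain and closed by properness. So it is a homeomorphism onto $\R^D$. Since $\kappa$ is a continuous injection, both $\mathsf S$ and $\kappa$ are homeomorphisms. \qed

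\section{Relation to higher Teichm\"uller spaces and convex polygons}

\begin{proof}[Proof of Corollary \ref{corFG}]
Fix a chain; it has $2s_p$ points on the circle at $p$. A Stokes configuration is determined by $\rho$ and its flags on the chain. By \eqref{jumps}, the only constraint on these flags is that consecutive ones are transverse. By Lemma \ref{chain}(b), the configuration is positive exactly when this framed local system is positive in the sense of \cite{FG}. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corpoly}]
Put $N=n+d$. The pole at infinity is regular of slope $N/n$, and the $a_j$ are the vertices of a regular $n$-gon centered at the origin. The spaces $\xi^k$ with $k$ odd jump together at intervals of $2\pi/n$. Those with $k$ even jump halfway between. So $\xi^1$ takes a cyclic sequence of $N$ values $y_1,\dots,y_N\in\R P^{n-1}$.

When $\xi^k$ jumps, its old and new values span $\xi^{k+1}$. By induction, the values of $\xi^k$ are the spans of $k$ consecutive points $y_i$. A Stokes configuration is thus the same thing as a cyclic sequence of $N$ points in which any $n$ consecutive ones are independent.

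The lines of a positive tuple of flags form a convex polygon \cite[\S9]{FG}. So, for a positive configuration, the $y_i$ have lifts whose ordered maximal minors are non-negative. The cyclically consecutive minors are non-zero. This characterizes the top cell of the non-negative Grassmannian \cite{Po,Oh}, so all the minors are positive.

We obtain a continuous injection of $\cX^+\cong\R^D$ into the space of convex $N$-gons modulo $G$. Its image is closed, because positivity of a configuration is a closed condition. The target is the positive Grassmannian modulo its torus, a connected manifold of dimension $(n-1)(d-1)=D$. By invariance of domain the injection is a homeomorphism.

Finally, if $n$ and $d$ are coprime then $\nu_p=0$ in Lemma \ref{affine}. The sections of $L_{n-j}$ are spanned by the $z^i\,dz^{n-j}$ with $n(i+1)+d(j+1)<nd$. So the displayed polynomials are exactly those with the principal part of $\lambda^n-z^d$.
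\end{proof}

\appendix

\section{Proof of Lemma \ref{decay}}

Compatibility says that $H^{-1}=\overline H$. Simpson's estimate (\cite[Lemma 2.7]{Si2}; see also \cite[\S2]{Mo2}) bounds $|\Phi|_h$ at the center of a disk of radius $1/2$, in terms of $n$ and a bound for the eigenvalues on that disk. So $|\Phi|_h\leq C$ for $|w|\leq R-1/2$.

The projection onto the $j$-th eigenline is a polynomial in $\Phi$ with bounded coefficients. Its $h$-norm is $(H_{jj}(H^{-1})_{jj})^{1/2}=H_{jj}$. Hence $H$ and $H^{-1}$ are bounded for $|w|\leq R-1/2$. By interior regularity, so are their derivatives on $|w|\leq1/4$.

The metric with matrix $I$ is also harmonic. Simpson's identity \cite[Lemma 3.1]{Si1} therefore gives
\[
\Delta\tr H\geq c\,\big|[\Phi,H]H^{-1/2}\big|^2\geq c'\sum_{i\neq j}|H_{ij}|^2 .
\]
The matrix $H-H^{-1}=H-\overline H$ has zero diagonal, so the last sum is at least $\frac14|H-H^{-1}|^2$. The function
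\[
v=\tr H-n=\tfrac12\tr(H+H^{-1}-2I)
\]
is comparable to both $|H-H^{-1}|^2$ and $|H-I|^2$. Thus $v$ is bounded and $\Delta v\geq c''v$.

Comparison with the radial solution of $\Delta v=c''v$ shows that $v$ is exponentially small in $R$ on $|w|\leq1/4$. So is $|H-I|$. Interpolating with the bound on second derivatives gives the same for $|dH|$. \qed

\begin{thebibliography}{HTTW}

\bibitem[BB]{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).

\bibitem[DW]{DW} D. Dumas and M. Wolf, \emph{Polynomial cubic differentials and convex polygons in the projective plane}, Geom. Funct. Anal. 25 (2015).

\bibitem[Ev]{Ev} P. Evans, \emph{Polynomial almost-complex curves in $\hat{\mathbb S}^{2,4}$}, preprint, 2022.

\bibitem[FG]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

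\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. 234 (2013).

\bibitem[GIL]{GIL} M. Guest, A. Its and C.-S. Lin, \emph{Isomonodromy aspects of the tt* equations of Cecotti and Vafa I. Stokes data}, Int. Math. Res. Not. (2015).

\bibitem[Gu]{Gu} S. Gupta, \emph{Harmonic maps and wild Teichm\"uller spaces}, J. Topol. Anal. 13 (2021).

\bibitem[GW]{GW} S. Gupta and M. Wolf, \emph{Meromorphic quadratic differentials and measured foliations on a Riemann surface}, arXiv:1612.08043.

\bibitem[HTTW]{HTTW} Z.-C. Han, L.-F. Tam, A. Treibergs and T. Wan, \emph{Harmonic maps from the complex plane into surfaces with nonpositive curvature}, Comm. Anal. Geom. 3 (1995).

\bibitem[Hi1]{Hi1} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[Hi2]{Hi2} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

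\bibitem[HM]{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem[La]{La} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[Le]{Le} N. Levinson, \emph{The asymptotic nature of solutions of linear systems of differential equations}, Duke Math. J. 15 (1948).

\bibitem[LM]{LM} Q. Li and T. Mochizuki, \emph{Harmonic metrics of generically regular semisimple Higgs bundles on noncompact Riemann surfaces}, Tunis. J. Math. 5 (2023).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Total positivity in reductive groups}, in Lie Theory and Geometry, Progr. Math. 123, Birkh\"auser, 1994.

\bibitem[Mo1]{Mo1} T. Mochizuki, \emph{Harmonic bundles and Toda lattices with opposite sign II}, Comm. Math. Phys. 328 (2014).

\bibitem[Mo2]{Mo2} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

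\bibitem[Ni]{Ni} X. Nie, \emph{Poles of cubic differentials and ends of convex $\R P^2$-surfaces}, J. Differential Geom. 123 (2023).

\bibitem[Oh]{Oh} S. Oh, \emph{Positroids and Schubert matroids}, J. Combin. Theory Ser. A 118 (2011).

\bibitem[Po]{Po} A. Postnikov, \emph{Total positivity, Grassmannians, and networks}, arXiv:math/0609764.

\bibitem[Si1]{Si1} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Si2]{Si2} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[TW]{TW} A. Tamburelli and M. Wolf, \emph{Planar minimal surfaces with polynomial growth in the $\mathrm{Sp}(4,\R)$-symmetric space}, Amer. J. Math. 146 (2024).

\bibitem[Wa]{Wa} T. Wan, \emph{Constant mean curvature surface, harmonic maps, and universal Teichm\"uller space}, J. Differential Geom. 35 (1992).

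\bibitem[WA]{WA} T. Wan and T. Au, \emph{Parabolic constant mean curvature spacelike surfaces}, Proc. Amer. Math. Soc. 120 (1994).

\bibitem[Wo]{Wo} M. Wolf, \emph{The Teichm\"uller theory of harmonic maps}, J. Differential Geom. 29 (1989).

\end{thebibliography}

\end{document}
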